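\documentclass[reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{prob}[thm]{Problem}

\numberwithin{thm}{section}
\numberwithin{equation}{section}

\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Int}{Int}
\newcommand{\R}{\mathbb R}
\newcommand{\step}[1]{\medskip\noindent\textit{#1.}}

\title[Four-dimensional geodesic spaces]{Topological regularity of four-dimensional geodesic spaces without curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete geodesic topological $4$-manifold is homeomorphic to $\R^4$ if any two points are joined by only one locally shortest path, or if its balls are strictly convex.
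Under the local version of either condition, small balls in a homology $4$-manifold are cones over closed $3$-manifolds, so the singular set is discrete.
No curvature bound is assumed, and geodesics may branch.
This removes the curvature hypothesis from the four-dimensional theorems of Lytchak--Nagano, Lytchak--Nagano--Stadler, and Fujioka--Gu.
It also contains Thurston's theorem on four-dimensional G-spaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

The topology of four-dimensional geodesic spaces has been understood under two different kinds of hypotheses.
The first is an upper curvature bound.
Building on work of Thurston \cite{Th:cat}, Lytchak--Nagano \cite{LN} and Lytchak--Nagano--Stadler \cite{LNS} showed that a CAT($0$) homology manifold has a discrete singular set and that a CAT($0$) topological $4$-manifold is Euclidean.
Fujioka--Gu \cite{FG:top} proved the same for \textit{BNPC spaces}, that is, complete geodesic spaces in which the distance between any two constant-speed shortest paths is a convex function.
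The second hypothesis is that geodesics extend uniquely, as in Busemann's \textit{G-spaces} \cite{Bu}.
Thurston \cite{Th:g} proved that four-dimensional G-spaces are manifolds.

Each hypothesis serves to control the branching of geodesics.
A curvature bound makes the branching quantitatively small near a given point, while the G-space axioms forbid it.
We show that neither kind of control is needed in dimension four.
It suffices to keep one of two qualitative consequences of nonpositive curvature: the uniqueness of geodesics, or the strict convexity of balls.

\subsection{Main results}\label{sec:main}

As in \cite{FG:top}, a \textit{geodesic} is a curve that is \emph{locally} a shortest path.

\begin{dfn}\label{dfn:adm}
A locally compact metric space $X$ is \textit{admissible} if every point has a neighborhood $\Omega$ such that any two points of $\Omega$ are joined by a shortest path in $X$, and at least one of the following holds.
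\begin{itemize}
\item[(U)] Any two points of $\Omega$ are joined by at most one geodesic contained in $\Omega$.
\item[(C)] If $p,x,y\in\Omega$ and $m$ is an interior point of a shortest path from $x$ to $y\neq x$, then $d(p,m)<\max\{d(p,x),d(p,y)\}$.
\end{itemize}
\end{dfn}

Locally compact spaces that are locally BNPC or locally CAT($\kappa$) satisfy both conditions, and every G-space satisfies (U).
Homology manifolds are understood to be separable and finite-dimensional.

\begin{thm}\label{thm:sing}
Let $X$ be an admissible homology $4$-manifold and $o\in X$.
For every sufficiently small $r>0$, the metric sphere $S(o,r)$ is a closed $3$-manifold, and the ball $B(o,r)$ is homeomorphic to the open cone over it, with vertex $o$.
In particular, the non-manifold points of $X$ form a discrete set.
\end{thm}

\begin{thm}\label{thm:reg}
A separable, finite-dimensional admissible space is a topological $4$-manifold if and only if, at every point, the small punctured balls are homotopy equivalent to $S^3$.
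In this case the small metric spheres around every point are homeomorphic to $S^3$.
\end{thm}

\begin{thm}\label{thm:four}
Let $X$ be a complete, admissible geodesic space that is a topological $4$-manifold.
Let $p\in X$ and $0<R\le\infty$.
If any two points of $B(p,R)$ are joined by a unique shortest path, then $B(p,R)$ is homeomorphic to $\R^4$.
\end{thm}

The case $R=\infty$ is a Cartan--Hadamard theorem that makes no reference to curvature.

\begin{cor}\label{cor:four}
Let $X$ be a complete geodesic space that is a topological $4$-manifold.
If any two points are joined by only one geodesic, or if \textup{(C)} holds with $\Omega=X$, then $X$ is homeomorphic to $\R^4$.
\end{cor}

One part of the local theory survives in higher dimensions.

\begin{thm}\label{thm:link}
Let $X$ be an admissible homology $n$-manifold, $n\ge3$.
At every point outside a closed discrete set, the small punctured balls are homotopy equivalent to $S^{n-1}$.
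\end{thm}

\subsection{Comments}\label{sec:com}

For BNPC spaces, Corollary \ref{cor:four} is \cite[Theorem 1.3]{FG:top}, which settled the last case of a question of Gromov \cite{Gr}.
For locally BNPC spaces, Theorem \ref{thm:reg} and the discreteness in Theorem \ref{thm:sing} are the four-dimensional cases of \cite[Theorems 1.1, 1.2]{FG:top}.
Since G-spaces are topologically homogeneous, Theorem \ref{thm:sing} also recovers the main theorem of \cite{Th:g}.

Two recent papers are closely related.
The structure theory of \cite{FG:geo} retains the BNPC condition.
In \cite{FG:conv}, Fujioka--Gu prove in all dimensions that G-spaces with convex balls are manifolds, using the homogeneity that comes from nonbranching.
They suggest developing a theory of singular spaces with strictly convex balls.
Our results under (C) provide the topological part of such a theory in dimension four.

\begin{ex}
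By \cite[Appendix]{FG:conv}, the plane carries a G-space metric with unique geodesics in which the balls around a dense set of points are not convex.
Take its $\ell^2$-product with the Euclidean cone over a circle of length greater than $2\pi$.
The product has unique geodesics, but it is neither locally BNPC nor a G-space.
\end{ex}

Singular points do occur in Theorem \ref{thm:sing}, as the CAT($0$) cone over a suitably scaled Poincar\'e sphere shows.
Corollary \ref{cor:four} fails in every dimension $\ge5$ by Davis--Januszkiewicz \cite{DJ}.

We do not prove the discreteness of the singular set in dimensions $\ge5$; under (U), this would imply Busemann's open conjecture that finite-dimensional G-spaces are manifolds.
We also do not know whether admissibility can be omitted from Theorem \ref{thm:four}.
See Section \ref{sec:prob}.

\subsection{Main tool}\label{sec:tool}

The proofs in \cite{LN}, \cite{LNS}, and \cite{FG:top} rest on strainers, whose existence requires estimates on angles.
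We replace them by the qualitative notion of a point that is \textit{free} for a pair $(p,q)$.
Under (U), this means that the shortest paths from $p$ and from $q$ have no common continuation beyond the point.
Our key observation, Lemma \ref{lem:key}, is that every point $x\neq o$ near $o$ is free for some pair $(o,q)$.
Its proof uses only compactness.

Near a free point, one function can be both increased and decreased along shortest paths, so its level sets are locally contractible homology $3$-manifolds.
Duality allows us to cut these once more by a function that we can only decrease.
The resulting fibers are surfaces, and this leads to Theorem \ref{thm:sing}.

The global argument differs from \cite{LNS} and \cite{FG:top}, where one first shows that large spheres are manifolds and then applies \cite{Th:cat}.
We do not know that large spheres are even locally contractible.
Instead we push a covering space of a large sphere toward the center.
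Any obstruction would appear in a \emph{small} sphere around some point, and there it is excluded by Haken finiteness.

Several ingredients are adapted from earlier work.
Slicing by two distance functions and the homological study of the slices go back to Thurston \cite{Th:g}, \cite{Th:cat}.
The retraction estimate in Lemma \ref{lem:cap} is a variant of that of Krakus \cite{Kr}.
The use of strict convexity in Lemma \ref{lem:key} resembles Berestovskii's argument \cite{Be}.
We pass from fibrations to manifolds as in \cite{LN}, and Lemma \ref{lem:slab} is a version of an argument of McMillan \cite{Mc}.

\step{Organization}
Section \ref{sec:pre} fixes notation and states the results we quote.
Section \ref{sec:fac} collects facts about acyclic sets.
Section \ref{sec:key} contains the key lemma on free points, and Section \ref{sec:sli} constructs the slicing maps.
The main theorems are proved in Section \ref{sec:prf}.
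Section \ref{sec:prob} lists two problems.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}

We write $|xy|=d_x(y)=d(x,y)$, and
\[B(p,r)=\{d_p<r\},\quad\bar B(p,r)=\{d_p\le r\},\quad S(p,r)=\{d_p=r\}.\]
When the shortest path from $x$ to $p$ is unique, we denote it by $[x,p]$, and $\Phi_p(x,t)$ is its point at distance $t$ from $x$.
A set is \textit{star-shaped} about $p$ if it contains $[x,p]$ for each of its points $x$.

Unless otherwise stated, coefficients are in $\mathbb Z/2$, homology is singular, and cohomology is \v Cech.
A compact set is \textit{acyclic} if it has the cohomology of a point.
In particular, it is then nonempty and connected.
Manifolds have no boundary unless indicated.

\subsection{Admissible spaces}\label{sec:adm}

For local arguments we fix a point $o$ of an admissible space and rescale the metric so that $\bar B(o,100)$ is a compact subset of the neighborhood $\Omega$ in Definition \ref{dfn:adm}.
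We also fix one of the conditions (U), (C) that holds in $\Omega$, and call this the \textit{local setting} at $o$.

Shortest paths between points of $B(o,10)$ are unique.
This is clear under (U).
Under (C), two different shortest paths from $x$ to $y$ would contain points $m\neq m'$ with $|xm|=|xm'|$ and $|ym|=|ym'|$.
An interior point of a shortest path from $m$ to $m'$ would be strictly closer to both $x$ and $y$, which is impossible.

By compactness, these shortest paths depend continuously on their endpoints.
Thus small balls are contractible, and the inclusions between small concentric punctured balls are homotopy equivalences.
Under (U), overlapping shortest paths can be glued: for points of $B(o,10)$,
\begin{equation}\label{eq:glue}
y\in[x,z],\quad z\in[y,w],\quad y\neq z\quad\Longrightarrow\quad y,z\in[x,w].
\end{equation}
Indeed, the union of the two paths is a geodesic in $\Omega$.

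\subsection{Homology manifolds}

All spaces in this subsection and the next are locally compact, separable, finite-dimensional metric spaces.
Such a space is a \textit{homology $n$-manifold} if its integral local homology at every point is that of $\R^n$.

We also need the sheaf-theoretic version.
Let $\mathcal H_k(M)$ be the sheaf generated by $W\mapsto\operatorname{Hom}(H_c^k(W),\mathbb Z/2)$.
We call $M$ a \textit{generalized $m$-manifold} if $\mathcal H_m(M)$ is the constant sheaf $\mathbb Z/2$ and the other $\mathcal H_k(M)$ vanish.
For the following, see \cite{Br:ori} and \cite[Chapter V, especially Theorems 9.3 and 16.32]{Br}.

\begin{thm}\label{thm:hom}
\begin{enumerate}
\item A locally contractible homology $m$-manifold is a generalized $m$-manifold.
\item Let $M$ be a locally contractible generalized $m$-manifold, $W\subset M$ open, and $A\subset M$ closed.
Then $H_c^k(W\cap A)\cong H_{m-k}(W,W\setminus A)$, naturally with respect to inclusions of open sets.
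\item A generalized $2$-manifold is a topological surface.
\end{enumerate}
\end{thm}

\subsection{Hurewicz fibrations}

A map $f$ has \textit{locally uniformly contractible fibers} if every neighborhood $U$ of any point contains a neighborhood $V$ of that point such that $V\cap F\hookrightarrow U\cap F$ is null-homotopic for all fibers $F$.
We call a continuous map \textit{regular} if it is open and has this property.

The next theorem combines results of Ungar \cite{Un} and Ferry \cite{Fe}, in the form recorded in \cite[Theorems 4.5, 4.6, 4.8, 4.9]{LN}.

\begin{thm}\label{thm:fib}
Let $f:M\to Y$ be a regular surjection onto an open convex subset of $\R^k$.
\begin{enumerate}
\item If all fibers are contractible, then $f$ is a Hurewicz fibration.
\item If $f$ is proper and all fibers are closed $m$-manifolds, then $f$ is a trivial fiber bundle.
\end{enumerate}
Moreover, the total space of a Hurewicz fibration over an open interval whose fibers are $m$-manifolds is an $(m+1)$-manifold.
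\end{thm}

\subsection{Recognition theorems}

We use Perelman's solution of the Poincar\'e conjecture \cite{MT}, the triangulability of $3$-manifolds, and the following two theorems.

\begin{thm}[Haken; see {\cite[Theorem III.20]{Ja}}]\label{thm:hak}
For every compact irreducible $3$-manifold $M$ with boundary there is a number $k$ with the following property.
Among any $k$ disjoint, closed, connected, two-sided incompressible surfaces in $\Int M$, some two cobound a product region.
\end{thm}

\begin{thm}[Freedman {\cite[Corollary 1.2]{Fr}}]\label{thm:free}
A contractible open topological $4$-manifold that is simply connected at infinity is homeomorphic to $\R^4$.
\end{thm}

\section{Facts}\label{sec:fac}

This section uses neither (U) nor (C), only the uniqueness of shortest paths.

\subsection{Shadows and caps}

Let $X$ be a locally contractible homology $n$-manifold.

\begin{lem}\label{lem:sha}
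Suppose that $\bar B(o,\rho)$ is compact and that each of its points is joined to $o$ by a unique shortest path.
\begin{enumerate}
\item $S(o,\rho)$ has the cohomology of $S^{n-1}$.
\item Let $P\subset\bar B(o,\rho)$ be compact and contractible.
If $B(o,\rho)\setminus P$ is nonempty and star-shaped about $o$, then $P\cap S(o,\rho)$ is acyclic.
\item If $0<|ox|\le\rho$, then the \textit{shadow} $\{z\in S(o,\rho)\mid x\in[o,z]\}$ is acyclic.
In particular, $[o,x]$ extends to a shortest path of length $\rho$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $B=B(o,\rho)$.
Both $B$ and $\bar B(o,\rho)$ are contractible, and $H_c^k(B)\cong H_{n-k}(B)$.
This gives (1).
In (2) we have $H_c^k(P\cap B)\cong H_{n-k}(B,B\setminus P)=0$, so $P\cap S(o,\rho)$ has the same cohomology as $P$.
For (3), apply (2) to $P=\{z\in\bar B(o,\rho)\mid x\in[o,z]\}$, which is star-shaped about $x$.
\end{proof}

\begin{lem}\label{lem:cap}
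Let $A\subset X$ be a set whose points are joined by unique shortest paths depending continuously on the endpoints.
Let $r=|op|>0$.
Suppose that $\bar B(o,\rho)$ is compact and that all shortest paths from its points to $p$ lie in $A$.
Then $S(o,\rho)\cap\bar B(p,t)$ is acyclic whenever $|r-\rho|\le t<r+\rho$.
\end{lem}

\begin{proof}
Put $v=d_p-d_o$ and
\[P=\{y\in\bar B(o,\rho)\mid v(y)\le t-\rho\},\]
so that $P\cap S(o,\rho)=S(o,\rho)\cap\bar B(p,t)$.
The function $v$ does not decrease along shortest paths toward $o$, and $v(o)=r>t-\rho$.
Hence $B(o,\rho)\setminus P$ is nonempty and star-shaped about $o$.
Let $\pi:A\to\bar B(o,\rho)$ be the radial retraction.
Since $t\ge|r-\rho|$, we have $\pi(p)\in P$.

Let $y\in P$ and $y'\in[y,p]$.
If $y'\in\bar B(o,\rho)$, then $v(y')\le v(y)$, so $y'\in P$.
Otherwise
\[d_p(\pi y')\le d_p(y')+d_o(y')-\rho\le d_p(y)+d_o(y)-\rho\le v(y)+\rho\le t,\]
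so again $\pi y'\in P$.
Thus the geodesic contraction to $p$, composed with $\pi$, contracts $P$ in itself.
Now apply Lemma \ref{lem:sha}(2).
\end{proof}

\subsection{Separating spheres}

A single acyclic compact subset of $S^3$ need not have small simply connected neighborhoods.
The situation is better for a continuous nested family of such sets (cf.\ \cite{Mc}).

\begin{lem}\label{lem:slab}
Let $L$ be a compact, locally contractible generalized $3$-manifold with the cohomology of $S^3$.
Let $g:L\to\R$ be continuous and $s<t$.
Suppose that
\begin{enumerate}
\item $\{g\le c\}$ is acyclic for every $c\in[s,t]$;
\item $W=\{s<g<t\}$ is a $3$-manifold, and every loop in $W$ is null-homotopic in $L$.
\end{enumerate}
Then some PL $2$-sphere in $W$ separates $\{g\le s\}$ from $\{g\ge t\}$ in $L$.
\end{lem}

\begin{proof}
Triangulate $W$ and suppose that there is no such sphere.
By duality, $\{g>c\}$ has the homology of a point for $c\in[s,t]$.
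Also by duality, every closed connected surface in $W$ cuts $L$ into two components, and is therefore two-sided.

\step{Step 1}
Let $s<c<c'<t$.
The frontier of a suitable neighborhood of $\{g\le c\}$ is a closed PL surface in $\{c<g<c'\}$ separating the connected sets $\{g\le c\}$ and $\{g>c'\}$.
Since $H^1(L)=0$, one component of this surface already separates them.
We call such a component a \textit{cut} over $(c,c')$.

Choose disjoint intervals $J_-<J<J_+$ with closures in $(s,t)$, and cuts $\Sigma_\pm$ over $J_\pm$.
They cobound a compact $3$-manifold $M\subset W$ containing $g^{-1}(J)$.
By assumption, a PL sphere in $\Int M$ does not separate $\Sigma_-$ from $\Sigma_+$, so it bounds a compact submanifold $Q\subset M$.
By van Kampen's theorem, $\pi_1(Q)$ is a free factor of $\pi_1(L)$, and hence it is trivial by (2).
By the Poincar\'e conjecture, $Q$ is a ball.
Thus $M$ is irreducible.

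\step{Step 2}
Take $k$ as in Theorem \ref{thm:hak}, disjoint intervals $J_1<\dots<J_k$ in $J$, and cuts $\Sigma_i$ over $J_i$.
Compress $\bigcup\Sigma_i$ in $M$, along discs meeting it only in their boundaries, until this is no longer possible.
By the usual innermost-circle argument, every resulting component other than a sphere is incompressible in $M$.

Compression preserves the intersection number with an arc from $\Sigma_-$ to $\Sigma_+$.
Hence some component $T_i$ arising from $\Sigma_i$ separates $\Sigma_-$ from $\Sigma_+$, and so it is not a sphere.
We may choose the boundary of each compressing disc off the discs attached earlier.
Then $T_i$ is contained in $\Sigma_i$ except for finitely many disjoint discs.
In particular, every class in $H_1(T_i)$ is represented in $T_i\cap g^{-1}(J_i)$.

\step{Step 3}
For some $i<j$, the surfaces $T_i=T\times\{0\}$ and $T_j=T\times\{1\}$ cobound a product $T\times[0,1]$.
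Choose $c$ between $J_i$ and $J_j$.
The classes of $H_1(T_i)$ are represented in $\{g<c\}$, and those of $H_1(T_j)$ in $\{g>c\}$.
Since $H_1(\{g>c\})=0$, all mod $2$ linking numbers in $L$ between these classes vanish.
On the other hand, for $\alpha,\beta\in H_1(T)$,
\[\lk(\alpha\times0,\beta\times1)+\lk(\alpha\times1,\beta\times0)=\alpha\cdot\beta.\]
To see this, move both copies of $\beta$ to the level $1/2$ and intersect with $\alpha\times[0,1]$.
Thus the intersection form of $T$ vanishes and $T$ is a sphere, a contradiction.
\end{proof}

\section{Key lemmas}\label{sec:key}

Throughout this section, $X$ is an admissible homology $n$-manifold, and we work in the local setting at $o$.

\subsection{Free points}

For distinct $p,x\in B(o,1)$, let
\[Z(p,x)=\{z\mid|xz|=1,\ x\in[p,z]\}\]
be the set of endpoints of the unit extensions of $[p,x]$.
It is nonempty by Lemma \ref{lem:sha}(3), and the relation $z\in Z(p,x)$ is preserved under limits.

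\begin{dfn}\label{dfn:free}
Let $p,q,x\in B(o,1)$ with $x\neq p,q$.
We say that $x$ is \textit{free} for $(p,q)$ if
\begin{itemize}
\item $Z(p,x)\cap Z(q,x)=\emptyset$, in case (U);
\item $|zq|<1$ for all $z\in Z(p,x)$, in case (C).
\end{itemize}
\end{dfn}

By compactness, this is an open condition on $(p,q,x)$.
The next lemma takes the place of the almost nonbranching property of \cite[Section 4.1]{FG:top}.

\begin{lem}\label{lem:key}
Let $x_k\in B(o,1)\setminus\{y\}$ be distinct points converging to $y\in B(o,1)$.
Then there are $k<l$ such that $x_l$ is free for $(y,x_k)$.
\end{lem}

\begin{proof}
Suppose not.
For all $k<l$ there is then $z_{kl}\in Z(y,x_l)$ such that $z_{kl}\in Z(x_k,x_l)$ in case (U), and $|z_{kl}x_k|\ge1$ in case (C).
Passing to a diagonal subsequence, we may assume that $z_{kl}\to z_k$ as $l\to\infty$ for each $k$, and that $z_k\to z$.
Then $|yz_k|=1$, and
\[y\in[z_k,x_k]\ \text{ in case (U)},\qquad|z_kx_k|\ge1\ \text{ in case (C)}.\]
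Choose $k$ with $|z_kz|<1/3$, and then $l>k$ with $|z_{kl}z_k|<1/3$ and $|z_lz|<1/3$.
It follows that
\begin{equation}\label{eq:close}
|z_lz_{kl}|<1.
\end{equation}

In case (U), we have $y\in[z_l,x_l]$ and $x_l\in[y,z_{kl}]$.
By \eqref{eq:glue}, $|z_lz_{kl}|=2+|yx_l|$, contradicting \eqref{eq:close}.
In case (C), $x_l$ is an interior point of $[y,z_{kl}]$, so \eqref{eq:close} gives
\[1\le|z_lx_l|<\max\{|z_ly|,|z_lz_{kl}|\}=1.\qedhere\]
\end{proof}

\begin{cor}\label{cor:key}
\begin{enumerate}
\item There is $\rho_0\in(0,1)$ such that every point of $B(o,\rho_0)\setminus\{o\}$ is free for $(o,q)$ for some $q\in B(o,1)$.
\item If $0<\rho<1$, then all but finitely many points of $S(o,\rho)$ are free for some pair of points of $B(o,\rho)$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), apply Lemma \ref{lem:key} to a sequence of counterexamples converging to $o$.
For (2), apply it to a convergent sequence of distinct counterexamples.
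One of them is then free for a pair of points of $S(o,\rho)$.
By openness, we can move both points of the pair slightly toward $o$.
\end{proof}

\subsection{Two-sided functions}

Suppose that $x$ is free for $(p,q)$, and put
\begin{equation}\label{eq:h}
h=d_p-d_q\ \text{ in case (U)},\qquad h=d_p\ \text{ in case (C)}.
\end{equation}

\begin{lem}\label{lem:two}
On a neighborhood $N$ of $x$, the function $h$ strictly decreases along shortest paths toward $p$ and strictly increases along shortest paths toward $q$.
Moreover, $h|_N$ is regular.
\end{lem}

\begin{proof}
Let $N$ be an open neighborhood consisting of free points, and let $y\in N$.

In case (U), $h$ is nonincreasing along $[y,p]$.
Suppose that $h(y')=h(y)$ for some $y'\in[y,p]$ with $y'\neq y$.
Then $y'\in[y,q]$ as well.
By \eqref{eq:glue}, every $z\in Z(p,y)$ belongs to $Z(q,y)$, a contradiction.
The argument for $q$ is symmetric.

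In case (C), the claim for $p$ is trivial.
Let $y'\in[y,q]$ with $y'\neq y$, and let $z\in Z(p,y)$.
Since $|zq|<1=|zy|$, condition (C) gives $|zy'|<1$.
Hence $|py'|\ge|pz|-|zy'|>|py|$.

Now fix a small $\tau>0$.
For $y$ near $x$, the function $h$ is strictly monotone on the broken path from $\Phi_p(y,\tau)$ through $y$ to $\Phi_q(y,\tau)$.
For $(y,s)$ near $(x,h(x))$, this path therefore contains a unique point $R(y,s)$ with $h(R(y,s))=s$.
By uniqueness, $R$ is continuous, and $R(y,h(y))=y$.
The curve $s\mapsto R(x,s)$ shows that $h$ is open at $x$.
Composing the geodesic contraction to $x$ with $R(\cdot,s)$ gives uniform local contractions of the fibers.
The same argument applies at every point of $N$.
\end{proof}

\section{Slicing maps}\label{sec:sli}

In Section \ref{sec:des} we show that a function that can be pushed down has homologically regular level sets.
In Section \ref{sec:surf} we apply this twice to slice $X$ by surfaces.
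In Section \ref{sec:fibr} we assemble the surfaces into $3$-manifolds.

\subsection{Descents}\label{sec:des}

Let $M$ be a locally contractible generalized $m$-manifold and $g:M\to\R$ a continuous function.

\begin{dfn}\label{dfn:des}
A \textit{descent} for $g$ at $x\in M$ is a continuous map $\Psi:N\times[0,\tau]\to M$, where $N$ is a neighborhood of $x$ and $\tau>0$, such that $\Psi(y,0)=y$ and $g(\Psi(y,t))<g(y)$ for all $t>0$.
\end{dfn}

For $c\in\R$ put $F=g^{-1}(c)$.
For open $W\subset M$, the closed cover by $\{g\le c\}$ and $\{g\ge c\}$ gives a Mayer--Vietoris map
\[\partial_W:H_c^k(W\cap F)\to H_c^{k+1}(W).\]

\begin{lem}\label{lem:des}
Suppose that $g$ has a descent $\Psi$ at $x$.
Every relatively compact open neighborhood $U$ of $x$ contains an open neighborhood $V$ of $x$ such that, for all $k$ and all $c$ near $g(x)$,
\begin{enumerate}
\item the kernel of $\partial_V$ maps to zero in $H_c^k(U\cap F)$;
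\item the image of $H_c^{k+1}(V)\to H_c^{k+1}(U)$ lies in the image of $\partial_U$.
\end{enumerate}
Suppose in addition that $\Psi$ preserves a continuous function $h$ whose level sets are locally contractible generalized manifolds.
Then \textup{(1)} and \textup{(2)} also hold inside every level set of $h$, with the same $V$ and the same range of $c$.
\end{lem}

\begin{proof}
Choose $\varepsilon>0$ with $\bar B(x,2\varepsilon)\subset U\cap\Int N$.
Choose $\chi:M\to[0,1]$ with compact support in $\Int N$ and equal to $1$ on $\bar B(x,2\varepsilon)$.
For small $\tau'>0$, the formula $\psi_t(y)=\Psi(y,t\tau'\chi(y))$, $0\le t\le1$, defines a homotopy of $M$ that starts at the identity, does not increase $g$, and moves points by less than $\varepsilon$.
There is $\delta>0$ with $g\circ\psi_1\le g-2\delta$ on $\bar B(x,2\varepsilon)$.
Put $V=B(x,\varepsilon)\cap\{|g-g(x)|<\delta\}$.
For $|c-g(x)|<\delta$ we have
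\begin{align}
\psi_t(V)&\subset U,&\psi_1(V)&\subset\{g<c\},\label{eq:up}\\
\psi_t(M\setminus U)&\subset M\setminus V,&\psi_1(\{g\le c\})&\subset M\setminus V.\label{eq:down}
\end{align}

By duality, the map $H_c^k(V\cap\{g\ge c\})\to H_c^k(U\cap\{g\ge c\})$ is identified with
\[H_{m-k}(V,V\cap\{g<c\})\to H_{m-k}(U,U\cap\{g<c\}).\]
This vanishes by \eqref{eq:up}.
Next put $A=\{g\le c\}$.
The map $H_c^k(V\cap A)\to H_c^k(U\cap A)$ is induced by the inclusion of closed pairs $(A,A\setminus U)\to(A,A\setminus V)$.
By \eqref{eq:down}, this inclusion is homotopic to a map with image in $A\setminus V$, so it also induces zero.
Now (1) and (2) follow by comparing the Mayer--Vietoris sequences of $V$ and $U$.
If $\Psi$ preserves $h$, then so does $\psi$, and the same proof applies in each level set of $h$.
\end{proof}

\begin{cor}\label{cor:des}
If $g$ has a descent at every point of a level set $F$, then $F$ is a generalized $(m-1)$-manifold.
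\end{cor}

\begin{proof}
The duals of the maps $\partial_W$ define a sheaf morphism $\mathcal H_{k+1}(M)|_F\to\mathcal H_k(F)$.
It is surjective on stalks by Lemma \ref{lem:des}(1) and injective on stalks by Lemma \ref{lem:des}(2).
\end{proof}

In particular, in the local setting at $o$, the spheres $S(o,\rho)$ with $0<\rho<1$ are generalized manifolds, because $\Phi_o$ is a descent for $d_o$.

\subsection{Definition and regularity}\label{sec:surf}

Let $X$ be an admissible homology $4$-manifold, in the local setting at $o$.

\begin{dfn}\label{dfn:sli}
Let $x\neq o$ be free for $(p,q)$, and let $h$ be as in \eqref{eq:h}.
Let $g$ be a continuous function that, near $x$, is nonincreasing along shortest paths toward $p$ and toward $q$, and strictly decreasing along shortest paths toward $o$.
We call $f=(g,h)$ a \textit{slicing map} at $x$.
\end{dfn}

There are two examples.
In both, $d_o$ is a linear combination of $g$ and $h$.

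\begin{ex}\label{ex:U}
In case (U), let $x\notin[o,q]$ be free for $(o,q)$.
Then $f=(d_o+d_q,d_o-d_q)$ is a slicing map at $x$.
Indeed, $g=d_o+d_q$ is nonincreasing toward both $o$ and $q$.
If $g(y')=g(y)$ for some $y'\in[y,o]$ with $y'\neq y$, then $y\in[y',q]$.
By \eqref{eq:glue} this gives $y\in[o,q]$, which is false for $y$ near $x$.
\end{ex}

\begin{ex}\label{ex:C}
In case (C), let $x\in S(o,\rho)$ be free for a pair $p,q\in B(o,\rho)$.
Then $f=(d_o,d_p)$ is a slicing map at $x$, by the convexity of the balls around $o$.
\end{ex}

\begin{prop}\label{prop:sli}
A slicing map at $x$ is regular on a neighborhood $N$ of $x$, and its fibers in $N$ are topological surfaces.
\end{prop}

\begin{proof}
Take an open neighborhood $N$ on which Lemma \ref{lem:two} and the conditions of Definition \ref{dfn:sli} hold.
The level sets $H_s=N\cap h^{-1}(s)$ are locally contractible.
Since $\Phi_p$ is a descent for $h$, they are generalized $3$-manifolds by Corollary \ref{cor:des}.
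With $R$ as in the proof of Lemma \ref{lem:two}, put
\[\Psi(y,t)=R(\Phi_o(y,t),h(y)).\]
The map $R$ moves points toward $p$ or $q$, so it does not increase $g$.
Hence $\Psi$ is a descent for $g$ at $x$ that preserves $h$.
Such a descent exists at every point of $N$.
By Corollary \ref{cor:des} and Theorem \ref{thm:hom}(3), the fibers $F=H_s\cap g^{-1}(c)$ are surfaces.
It remains to check regularity, and it suffices to do so at $x$.

\step{Step 1}
We show that $f$ is open at $x$.
Given $U$, choose $V$ by Lemma \ref{lem:des}.
For $s$ near $h(x)$, the set $V\cap H_s$ is nonempty.
Therefore the map $H_c^3(V\cap H_s)\to H_c^3(U\cap H_s)$, which is the inclusion map on $H_0$, is nonzero.
By Lemma \ref{lem:des}(2), $H_c^2(U\cap F)\neq0$ for all $(c,s)$ near $f(x)$.
Thus $f(U)$ is a neighborhood of $f(x)$.

\step{Step 2}
We claim that every neighborhood $U$ of $x$ contains an open neighborhood $V$ such that, for all fibers $F$,
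\begin{equation}\label{eq:rank}
H_j(V\cap F)\to H_j(U\cap F)\ \text{ is zero for $j=1,2$ and has rank $\le1$ for $j=0$.}
\end{equation}
We may assume that $U$ is open and relatively compact in $N$.
Choose $V'\subset U$ by Lemma \ref{lem:des}.
Choose $V\subset V'$ so small that each $V\cap H_s$ is null-homotopic in $V'\cap H_s$ and that $g(V)$ lies in the allowed range of $c$.
By Lemma \ref{lem:des}(1), the map $H_c^{2-j}(V\cap F)\to H_c^{2-j}(U\cap F)$ vanishes on the kernel of the composition
\[H_c^{2-j}(V\cap F)\xrightarrow{\partial}H_c^{3-j}(V\cap H_s)\to H_c^{3-j}(V'\cap H_s).\]
By duality, the second arrow is $H_j(V\cap H_s)\to H_j(V'\cap H_s)$.
It is zero for $j>0$ and has rank at most one for $j=0$.
Poincar\'e duality on the surface $F$ now gives \eqref{eq:rank}.

\step{Step 3}
Apply Step 2 twice to obtain $W\subset V\subset U$.
By \eqref{eq:rank}, the surface $V\cap F$ has no compact component, and its mod $2$ intersection form vanishes.
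A simple closed curve in $W\cap F$ is null-homologous in $V\cap F$, so it bounds a compact subsurface there.
This subsurface has trivial intersection form and one boundary circle, and hence is a disc.

The fundamental group of a surface is normally generated by simple closed curves.
Thus all loops in $W\cap F$ are null-homotopic in $V\cap F$.
Moreover, $W\cap F$ is homotopy equivalent to a graph and lies in a single component of $V\cap F$.
Therefore $W\cap F\hookrightarrow V\cap F$ is null-homotopic.
\end{proof}

\subsection{Fibration property}\label{sec:fibr}

To apply Theorem \ref{thm:fib}(1) we need neighborhoods with contractible fibers.
We obtain them by filling in holes fiberwise; a related operation appears in \cite{BCS}.

\begin{lem}\label{lem:disc}
Let $N$ be a locally compact separable metric space and $f:N\to\R^2$ a regular map whose fibers are surfaces.
Every $x\in N$ has arbitrarily small open neighborhoods $V$ such that $f(V)$ is a round open disc and every fiber of $V\to f(V)$ is homeomorphic to $\R^2$.
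\end{lem}

\begin{proof}
Write $A_y=A\cap f^{-1}(y)$.
Choose open neighborhoods $O'\subset O\subset U$ of $x$, with $\bar U$ compact and arbitrarily small, such that all the inclusions $O'_y\subset O_y\subset U_y\subset N_y$ are null-homotopic.
Then $U_y$ contains no closed surface, and every simple closed curve in $O_y$ bounds a disc in $U_y$.

Put $C=\bar U\setminus O$.
Let $C^\infty$ be the union of all continua that lie in some $C_y$ and meet $\bar U\setminus U$.
It is compact, since a Hausdorff limit of such continua is again such a continuum.
Hence $V'=U\setminus C^\infty$ is open, and it contains $O$.

\step{Step 1}
We show that every simple closed curve $\gamma\subset V'_y$ bounds a disc in $V'_y$.
No component of the compact set $C_y$ meets both $\gamma$ and $\bar U\setminus U$.
Hence there is a set $K\subset U$, open and closed in $C_y$, that contains $\gamma\cap C_y$.
Choose a compact subsurface $Q\subset U_y$ that contains $K$ in its interior and misses $C_y\setminus K$.
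Then $\partial Q\subset O_y$, so each circle of $\partial Q$ bounds a disc in $U_y$.

Since $U_y$ contains no closed surface, any two of these discs are nested or disjoint, and each component of $Q$ lies in one of them.
Pushing $\gamma$ out of the interiors of the maximal discs, we homotope it within $U_y$ into $O_y$.
Thus $\gamma$ is null-homotopic in $U_y$ and bounds a disc $D\subset U_y$.
A continuum in $C_y$ joining $D$ to $\bar U\setminus U$ would meet $\gamma$, which misses $C^\infty$.
Therefore $D\subset V'_y$.
It follows that each component of $V'_y$ is homeomorphic to $\R^2$.

\step{Step 2}
Let $Y\subset f(O')$ be a round open disc around $f(x)$.
For $y\in Y$, let $V_y$ be the component of $V'_y$ containing $O'_y$.
It remains to show that $V=\bigcup_{y\in Y}V_y$ is open.

Join a point $z\in V_y$ to $O'_y$ by a path in $V_y$.
Cover the path by a chain of open sets $W_1,\dots,W_m\subset V'$ with $z\in W_1$ and $W_m\subset O'$, in which consecutive sets meet on the path.
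By regularity, we can arrange that each $(W_i)_{y'}$ lies in a single component of $V'_{y'}$, for every $y'$.
Since $f$ is open, all the sets $(W_i\cap W_{i+1})_{y'}$ are nonempty for $y'$ near $y$.
Hence $(W_1)_{y'}\subset V_{y'}$ for such $y'$.
\end{proof}

\begin{cor}\label{cor:sli}
In the situation of Example \ref{ex:U} or \ref{ex:C}, the function $d_o$ is regular near $x$, and its level sets are $3$-manifolds near $x$.
\end{cor}

\begin{proof}
Take $V$ as in Lemma \ref{lem:disc}.
By Theorem \ref{thm:fib}(1), $V\to f(V)$ is a Hurewicz fibration with fibers $\R^2$.
Each nonempty level set of $d_o|_V$ is the preimage of an open segment in $f(V)$.
It is therefore contractible, and it is a $3$-manifold by the last part of Theorem \ref{thm:fib}.
Since $V$ is arbitrarily small and $f$ is open, $d_o$ is regular.
\end{proof}

\section{Proofs}\label{sec:prf}

Section \ref{sec:loc} treats Theorems \ref{thm:sing}, \ref{thm:reg}, and \ref{thm:link}.
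Section \ref{sec:glo} treats Theorem \ref{thm:four}.

\subsection{Local results}\label{sec:loc}

\begin{proof}[Proof of Theorem \ref{thm:sing}]
Work in the local setting at $o$, and take $\rho_0$ from Corollary \ref{cor:key}(1).
We show that $d_o$ is regular on $B(o,\rho_0)\setminus\{o\}$ and that its fibers are $3$-manifolds.

\step{Step 1: case \textup{(U)}}
Let $x\in B(o,\rho_0)\setminus\{o\}$ be free for $(o,q)$.
If $x\notin[o,q]$, we apply Corollary \ref{cor:sli}.
Suppose that $x\in[o,q]$, and put $a=|ox|$, $\ell=|oq|$, and $g=d_o+d_q$.
Since $\{g=\ell\}=[o,q]$, the sets
\[N_\eta=\{|d_o-a|<\eta,\ g<\ell+\eta\},\qquad\eta>0,\]
form a neighborhood basis at $x$.
For small $\eta$, all points of $N_\eta$ are free for $(o,q)$.
By Example \ref{ex:U} and Proposition \ref{prop:sli}, the proper map
\[(d_o,g):N_\eta\setminus[o,q]\to(a-\eta,a+\eta)\times(\ell,\ell+\eta)\]
is regular and its fibers are closed surfaces.
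Its domain is nonempty and it is both open and closed, so it is onto.
By Theorem \ref{thm:fib}(2), it is a trivial bundle with some fiber $\Sigma$.

For $|\rho-a|<\eta$, the fibers in $S(o,\rho)$ shrink to the point $S(o,\rho)\cap[o,q]$ as $g\to\ell$.
Hence $N_\eta\cap S(o,\rho)$ is the open cone over $\Sigma$.
Since $S(o,\rho)$ is a generalized $3$-manifold, $\Sigma$ has the mod $2$ homology of $S^2$, and so $\Sigma\cong S^2$.
Thus $N_\eta\cap S(o,\rho)\cong\R^3$ for all such $\rho$, which proves the claim at $x$.

\step{Step 2: case \textup{(C)}}
By Corollary \ref{cor:key}(1) and Lemma \ref{lem:two}, $d_o$ is regular on $B(o,\rho_0)\setminus\{o\}$.
Hence $L=S(o,\rho)$ is locally contractible for $0<\rho<\rho_0$.
It is a generalized $3$-manifold with the cohomology of $S^3$, by Corollary \ref{cor:des} and Lemma \ref{lem:sha}(1).
By Corollaries \ref{cor:key}(2) and \ref{cor:sli}, $L$ is a manifold outside a finite set.

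Let $x$ be a point of this finite set.
Choose $0<\varepsilon<\rho$ such that $L\cap B(x,\varepsilon)$ is null-homotopic in $L$ and contains no other point of the set.
By Lemma \ref{lem:cap}, $L\cap\bar B(x,c)$ is acyclic for $0<c\le\varepsilon$.
Lemma \ref{lem:slab}, applied to $d_x$ on the intervals $(2^{-i-1}\varepsilon,2^{-i}\varepsilon)$, gives nested $2$-spheres surrounding $x$ and converging to it.

Two consecutive spheres cobound a compact $3$-manifold in $L\cap B(x,\varepsilon)$.
Its fundamental group is a free factor of $\pi_1(L)$ and maps trivially to $\pi_1(L)$, so it is trivial.
By the Poincar\'e conjecture, this manifold is $S^2\times[0,1]$.
Thus $x$ has a neighborhood in $L$ homeomorphic to a $3$-ball, and $L$ is a manifold.

\step{Step 3}
In both cases, Theorem \ref{thm:fib}(2) shows that $d_o:B(o,\rho_0)\setminus\{o\}\to(0,\rho_0)$ is a trivial bundle whose fiber is a closed $3$-manifold.
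This is the required cone structure.
In particular, every point of $B(o,\rho_0)\setminus\{o\}$ is a manifold point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Suppose that $X$ is a topological $4$-manifold and $o\in X$.
The inclusion of a very small punctured ball around $o$ into a small one is a homotopy equivalence, and it factors through a copy of $\R^4\setminus\{0\}$.
Hence these punctured balls are simply connected.
By Theorem \ref{thm:sing} and the Poincar\'e conjecture, small spheres around $o$ are homeomorphic to $S^3$, and small punctured balls to $S^3\times\R$.

Conversely, suppose that small punctured balls are homotopy equivalent to $S^3$.
Since small balls are contractible, $X$ is a homology $4$-manifold.
By Theorem \ref{thm:sing}, each point has a neighborhood that is the open cone over a simply connected closed $3$-manifold.
This cone is homeomorphic to $\R^4$.
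\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:link}]
By Corollary \ref{cor:key}(1), it suffices to treat a point $x$ that is free for some pair $(p,q)$ in a local setting.
Let $V$ be a small open ball around $x$ on which Lemma \ref{lem:two} holds, and consider the open sets
\[A_p=\{y\in V\mid x\notin[y,p]\},\qquad A_q=\{y\in V\mid x\notin[y,q]\}.\]
They cover $V\setminus\{x\}$, because $h$ cannot both decrease and increase along $[y,x]$.
The geodesic contractions to $p$ and $q$ make them null-homotopic in $B(x,5)\setminus\{x\}$.
Since $V\setminus\{x\}\hookrightarrow B(x,5)\setminus\{x\}$ is a homotopy equivalence, they are also null-homotopic in $V\setminus\{x\}$.

By van Kampen's theorem, $\pi_1(V\setminus\{x\})$ is therefore the fundamental group of the graph recording the components of $A_p$, $A_q$, and $A_p\cap A_q$.
In particular, it is free.
But $V\setminus\{x\}$ has the integral homology of $S^{n-1}$ and $n\ge3$, so it is simply connected.
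As it is an ANR, the Hurewicz and Whitehead theorems show that it is homotopy equivalent to $S^{n-1}$.
\end{proof}

\subsection{Global results}\label{sec:glo}

Large spheres may have bad local topology, so we use covering spaces in place of fundamental groups.
A \textit{$G$-cover} is a principal bundle with discrete structure group $G$.

\begin{lem}\label{lem:cov}
Let $\pi:Y\to Y'$ be a continuous surjection of compact metric spaces with connected fibers.
If a $G$-cover of $Y$ has a section over every fiber of $\pi$, then it is the pullback of a $G$-cover of $Y'$.
\end{lem}

\begin{proof}
A section over a compact fiber extends to a neighborhood.
Since $\pi$ is closed, it extends to $\pi^{-1}(O)$ for an open neighborhood $O$ of the image point.
The transition functions between these sections are locally constant, and hence constant on the fibers.
They descend to a cocycle on $Y'$.
\end{proof}

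\begin{proof}[Proof of Theorem \ref{thm:four}]
The space $X$ is proper, so shortest paths between points of $B=B(p,R)$ depend continuously on their endpoints.
In particular, $B$ is contractible.
For $0<r<R$, write $S_r=S(p,r)$, and let $\pi_r:B\setminus B(p,r)\to S_r$ be the radial projection.
Fix $0<R'<R$.
By Lemma \ref{lem:sha}, $S_{R'}$ is connected, and for $r\le R'$ the map $\pi_r|_{S_{R'}}$ is onto with connected fibers.

\step{Step 1}
We show that every $G$-cover $E$ of $S_{R'}$ is trivial.
Let $T$ be the set of $r\in(0,R']$ such that $E$ has a section over every fiber of $\pi_r|_{S_{R'}}$.
It is an interval containing $R'$.
For $r\in T$, Lemma \ref{lem:cov} gives $E=\pi_r^*E_r$ for some $G$-cover $E_r$ of $S_r$.
For $r'<r$, the fibers of $S_r\to S_{r'}$ have diameter at most $2(r-r')$.
Hence $E_r$ has sections over them when $r'$ is close to $r$, and then $r'\in T$.
Thus $T=(r_1,R']$ for some $0\le r_1<R'$.

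Suppose that $r_1>0$, and let $o\in S_{r_1}$.
By Theorem \ref{thm:reg}, we can choose $0<\rho<\min\{r_1,R'-r_1\}$ such that $L=S(o,\rho)$ is homeomorphic to $S^3$.
Put
\[s=r_1+\rho/3,\qquad t=r_1+2\rho/3.\]
By Lemma \ref{lem:cap}, the function $d_p|_L$ satisfies the hypotheses of Lemma \ref{lem:slab} on $[s,t]$.
We obtain a $2$-sphere in $L$, one side $D$ of which satisfies
\[L\cap\{d_p\ge t\}\subset D\subset L\cap\{d_p>s\}.\]
The set $D$ is simply connected.

Since $s\in T$, the cover $E$ extends to the cover $\pi_s^*E_s$ of $B\setminus B(p,s)$, and this extension has a section over $D$.
Let $K\subset S_{R'}$ be the fiber of $\pi_{r_1}$ over $o$.
The projection $\pi_{r_1+\rho}$ maps $K$ into $L\cap S_{r_1+\rho}\subset D$.
As $\pi_s=\pi_s\circ\pi_{r_1+\rho}$ on $K$, it follows that $E$ has a section over $K$.
Since $o$ was arbitrary, $r_1\in T$, a contradiction.

Therefore $T=(0,R']$.
For small $r$, the sphere $S_r$ is homeomorphic to $S^3$, so $E_r$ and hence $E$ are trivial.

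\step{Step 2}
Let $0<r<R'<R$.
Every point of the open manifold $A=B\setminus\bar B(p,r)$ is joined to $S_{R'}$ by a radial segment in $A$, so $A$ is connected.
By Step 1, the universal cover of $A$ has a section over $S_{R'}$.
Thus every loop in $S_{R'}$ is null-homotopic in $A$.
Every loop in $B\setminus\bar B(p,R')$ can be homotoped radially into $S_{R'}$, and is therefore null-homotopic in $A$ as well.
This shows that $B$ is simply connected at infinity.
By Theorem \ref{thm:free}, $B$ is homeomorphic to $\R^4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:four}]
Under either hypothesis, $X$ is admissible and its shortest paths are unique; see Section \ref{sec:adm}.
Apply Theorem \ref{thm:four} with $R=\infty$.
\end{proof}

\section{Problems}\label{sec:prob}

Condition (U) concerns all geodesics.
It is natural to ask what happens if only shortest paths are assumed to be unique; compare Rolfsen's work \cite{Ro} in dimension three.

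\begin{prob}
Let $X$ be a complete geodesic topological $4$-manifold with unique shortest paths.
Is $X$ homeomorphic to $\R^4$?
\end{prob}

Section \ref{sec:glo} gives a positive answer whenever every point is the center of arbitrarily small metric spheres homeomorphic to $S^3$.
What is missing in general is a substitute for \eqref{eq:glue} in Sections \ref{sec:key} and \ref{sec:sli}.

\begin{prob}
Is the singular set of an admissible homology $n$-manifold discrete for $n\ge5$?
\end{prob}

Theorem \ref{thm:link} shows that the local fundamental groups at points present no obstruction.
Our slicing maps, however, lower the dimension only by two.
Under (U) the problem contains Busemann's conjecture, while under (C) the nonbranching case is settled in \cite{FG:conv}.

\end{document}
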